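# Stability and the Thomas–Fermi limit of the unitary Fermi gas

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the three-dimensional gas of spin-½ fermions with zero-range interaction is stable for every particle number and every scattering length, with a lower bound that is sharp for the balanced gas. We then prove a Lieb–Thirring inequality, construct the thermodynamic limit, and show that the Bertsch parameter is at least 1/5. Finally, we derive the Thomas–Fermi theory of the trapped gas throughout the BCS–BEC crossover. The main tool bounds the many-body energy from below by the two-body energy of the square root of the one-particle density matrix.

## 1. Introduction

### 1.1 The problem and previous results

Gamet [1] recently derived a Thomas–Fermi theory for $n$ trapped fermions with an attractive pair potential $-n^{d\beta-1}w(n^\beta x)$, for $d=1,2$ and $0<\beta<1/(d(d+1))$. The limiting functional has the form
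$$c\int\rho^{1+2/d}+\int V\rho-I\int\rho^2 ,$$
which is unbounded below when $d=3$.

The attractive gas studied in three-dimensional experiments is described by a different model. Two spin states interact through a force of negligible range, with scattering length $a$. The case $a=\infty$ is the *unitary Fermi gas*. Its energy is expected to be a universal positive multiple $\xi_{\rm B}$ of the free Fermi energy. Measurements give about $0.38$ for this *Bertsch parameter* [2].

It has been an open problem whether the energy of this model is bounded below at all [3, 4, 8]. For bosons it is not (the Thomas effect). For $N$ fermions of one species and $M$ of another, the previous results are as follows.

* The renormalized quadratic form was constructed by Dell'Antonio, Figari and Teta [5] and by Finco and Teta [6].
* Correggi, Dell'Antonio, Finco, Michelangeli and Teta [7] proved stability for $M=1$ under an $N$-dependent condition on the masses.
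* Moser and Seiringer proved stability for $M=1$ and all $N$ [8], and for $N=M=2$ [9], in ranges of mass ratios that include equal masses.
* Frank and Seiringer [10] proved a Lieb–Thirring inequality for a modified model, which has many-body point interactions and is nonnegative by construction.

To my knowledge, no other case was known, not even $3+2$. This paper settles the equal-mass problem for all $N$ and $M$, and then proves the three-dimensional counterpart of the semiclassical limit in [1]. Unequal masses and the approximation by finite-range potentials are not treated.

### 1.2 The model

Let $\kappa=1/a\in\mathbb R$ and $\kappa_+=\max(\kappa,0)$. We view elements of $\mathcal H_n=\bigwedge^nL^2(\mathbb R^3;\mathbb C^2)$ as $(\mathbb C^2)^{\otimes n}$-valued functions of $Z=(z_1,\dots,z_n)$. Put
$$r_{ij}=|z_i-z_j|,\qquad \Sigma_{ij}=\{r_{ij}=0\},\qquad \Sigma=\bigcup_{i<j}\Sigma_{ij},$$
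and let $\pi_{ij}$ be the orthogonal projection onto $\Sigma_{ij}$. A point of $\Sigma$ is *simple* if it lies on only one $\Sigma_{ij}$.

Let $\mathcal D_n$ consist of the compactly supported $\Psi\in\mathcal H_n$ that are smooth off $\Sigma$ and satisfy, for all $i<j$,
$$\Psi(Z)=\frac{e^{-\kappa r_{ij}}}{r_{ij}}\,\eta_{ij}(\pi_{ij}Z)\qquad\text{for small }r_{ij}. \tag{1}$$
Here $\eta_{ij}\in C_c^\infty(\Sigma_{ij})$ is supported in the simple points. This is the Bethe–Peierls condition $\Psi\sim(1/r-1/a)\eta$. By antisymmetry, only opposite spins interact.

The Hamiltonian acts on $\mathcal D_n$ as $-\Delta$, computed pointwise off $\Sigma$.

### 1.3 Results

For $\Psi\in\mathcal H_n$ and $\sigma\in\{\uparrow,\downarrow\}$, define the one-particle density matrix on $L^2(\mathbb R^3)$ by $\langle f,\gamma_\sigma f\rangle=\|a_\sigma(f)\Psi\|^2$, where $a_\sigma$ is the annihilation operator. The kernel of $\sqrt{\gamma_\sigma}$ lies in $L^2(\mathbb R^6)$, so it can be read as a wave function of one up and one down particle. Let $q^{(2)}_\kappa$ be the usual point-interaction form for these two particles, given in (7) below and set to $+\infty$ off its domain.

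**Theorem 1 (Stability).** *For all $n$ and $\kappa$, the operator $-\Delta$ on $\mathcal D_n$ is symmetric and bounded below. Let $H_{n,\kappa}$ be its Friedrichs extension, with form $q_\kappa$. Then $q_\kappa$ is the closure of the form of [5, 6]. Whenever $\kappa_\uparrow+\kappa_\downarrow=2\kappa$,*
$$q_\kappa(\Psi)\ \ge\ \tfrac12\,q^{(2)}_{\kappa_\uparrow}(\sqrt{\gamma_\uparrow})+\tfrac12\,q^{(2)}_{\kappa_\downarrow}(\sqrt{\gamma_\downarrow}). \tag{2}$$
*On the sector with $N$ up and $M$ down spins,*
$$H_{n,\kappa}\ \ge\ -\frac{4NM}{N+M}\,\kappa_+^2\ \ge\ -n\kappa_+^2 . \tag{3}$$
*If $N=M$ or $\kappa\le0$, the bottom of the spectrum equals $-n\kappa_+^2$.*

Thus the unitary gas has nonnegative energy. For $a>0$, no cluster has a lower energy per particle than the dimer.

Let $\rho_\Psi$ denote the total one-particle density, and put $c_{\rm TF}=\frac35(3\pi^2)^{2/3}$.

**Theorem 2 (Lieb–Thirring and Li–Yau inequalities).** *There is a universal $K>0$ such that every normalized $\Psi\in D(q_\kappa)$ satisfies*
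$$q_\kappa(\Psi)\ge K\int\rho_\Psi^{5/3}-2n\kappa_+^2. \tag{4}$$
*If $\kappa\le0$ and $\Psi$ is supported in $\Omega^n$ with $|\Omega|<\infty$, then*
$$q_\kappa(\Psi)\ge\tfrac15\,c_{\rm TF}\,n^{5/3}|\Omega|^{-2/3}. \tag{5}$$

For open $\Omega$, let $E(n,\Omega)$ be the infimum of $q_\kappa$ over normalized $\Psi\in\mathcal D_n$ supported in $\Omega^n$, with $E(0,\Omega)=0$. By spin rotation invariance, this equals the infimum over the sectors with $|N-M|\le1$.

**Theorem 3 (Thermodynamic limit).** *For $\rho\ge0$ the limit*
$$e_\kappa(\rho)=\lim_{L\to\infty,\ n/L^3\to\rho}L^{-3}E(n,(0,L)^3)$$
*exists and is convex and continuous in $\rho$. At unitarity,*
$$e_0(\rho)=\xi_{\rm B}\,c_{\rm TF}\,\rho^{5/3}\qquad\text{with}\qquad \tfrac15\le\xi_{\rm B}\le1 .$$

Let $V$ be continuous with $V(x)\to\infty$ as $|x|\to\infty$, and put $\hbar=n^{-1/3}$. Let $E_n(V)$ be the ground state energy of
$$\hbar^2H_{n,\kappa/\hbar}+\sum_iV(z_i),$$
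again defined by Friedrichs extension. In this scaling the scattering length is measured in units of the interparticle distance.

**Theorem 4 (Thomas–Fermi limit).** *For every $\kappa\in\mathbb R$,*
$$\lim_{n\to\infty}\frac{E_n(V)}n=\min\Big\{\int\big(e_\kappa(\rho)+V\rho\big):\ \rho\ge0,\ \int\rho=1\Big\}.$$
*Suppose that $\kappa=0$, or that all level sets of $V$ have measure zero. Then the minimizer $\rho_0$ is unique, and $\rho_{\Psi_n}/n\to\rho_0$ weakly as measures for all normalized $\Psi_n$ of energy $E_n(V)+o(n)$. For $\kappa=0$ there is a constant $\mu_0$ with*
$$\rho_0=\frac1{3\pi^2}\Big(\frac{(\mu_0-V)_+}{\xi_{\rm B}}\Big)^{3/2}.$$

Inequality (2) is a two-body analogue of the Hoffmann-Ostenhof inequality [11]. Reading the square root of a density matrix as a wave function was suggested by Lieb's spin reflection positivity [12]. The same device appears in the study of the Müller functional [13].

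## 2. The pair inequality

**Lemma 5.** *For $\Psi\in\mathcal H_n$ and $f,g\in L^2(\mathbb R^3)$,*
$$\|a_\uparrow(f)a_\downarrow(g)\Psi\|^2\le\langle f,\sqrt{\gamma_\uparrow}f\rangle\,\langle g,\sqrt{\gamma_\downarrow}\,g\rangle .$$

*Proof.* Fix a unit vector $\Phi\in\mathcal H_{n-2}$. Define an operator $S$ on $L^2(\mathbb R^3)$ by
$$\langle f,Sh\rangle=\langle\Phi,a_\uparrow(f)a_\downarrow(\bar h)\Psi\rangle .$$
The two annihilation operators anticommute, and $\|a_\sigma(f)\|\le\|f\|$. Therefore
$$|\langle f,Sh\rangle|\le\|h\|\,\|a_\uparrow(f)\Psi\|,\qquad |\langle f,Sh\rangle|\le\|f\|\,\|a_\downarrow(\bar h)\Psi\| .$$
These bounds say that $SS^*\le\gamma_\uparrow$ and $S^*S\le\overline{\gamma_\downarrow}$, where the bar conjugates the kernel. The square root is operator monotone, so $|S^*|\le\sqrt{\gamma_\uparrow}$ and $|S|\le\overline{\sqrt{\gamma_\downarrow}}$. The singular value decomposition and Cauchy–Schwarz give
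$$|\langle f,S\bar g\rangle|^2\le\langle f,|S^*|f\rangle\,\langle\bar g,|S|\bar g\rangle\le\langle f,\sqrt{\gamma_\uparrow}f\rangle\,\langle g,\sqrt{\gamma_\downarrow}\,g\rangle .$$
Take the supremum over $\Phi$. ∎

The operator-theoretic step is the Heinz–Kato inequality [14].

The use of the lemma is easiest to see in the attractive Hubbard model on a finite graph, with real symmetric hopping matrix $\mathsf h$ and coupling $U\ge0$. There it gives
$$\sum_\sigma{\rm tr}(\mathsf h\gamma_\sigma)-U\sum_x\langle n_{x\uparrow}n_{x\downarrow}\rangle\ \ge\ \frac12\sum_\sigma\Big(2\,{\rm tr}(\mathsf h\gamma_\sigma)-U\sum_x\sqrt{\gamma_\sigma}(x,x)^2\Big).$$
Each bracket is the energy of the two-particle wave function $\sqrt{\gamma_\sigma}(x,y)$, whose squared norm is ${\rm tr}\,\gamma_\sigma$. So on every graph the $n$-particle ground state energy is at least $n/2$ times the two-particle one. Nothing is lost in the coupling constant, which is why the argument survives renormalization.

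## 3. Proof of stability

### 3.1 The renormalized form

Fix a sector $\mathcal H_{N,M}=L^2_{\rm as}(\mathbb R^{3N})\otimes L^2_{\rm as}(\mathbb R^{3M})$ with $N,M\ge1$. Denote the positions by $x_i,y_j$ and the momenta by $p_i,k_j$. Let $H_0$ be the free Hamiltonian, with symbol $E_0=\sum p_i^2+\sum k_j^2$. For $\lambda>0$ put
$$G=(H_0+\lambda)^{-1},\qquad\|\varphi\|_\lambda^2=\|\nabla\varphi\|^2+\lambda\|\varphi\|^2 .$$

Let $h_t(x)=(4\pi t)^{-3/2}e^{-x^2/4t}$ and $h_{t,z}=h_t(\cdot-z)$. Define bounded maps $B_t:\mathcal H_{N,M}\to L^2(\mathbb R^3)\otimes\mathcal H_{N-1,M-1}$ by
$$(B_t\psi)(z,X,Y)=\sqrt{NM}\iint h_{t,z}(x)h_{t,z}(y)\,\psi(x,X;y,Y)\,dx\,dy .$$
Then $\|B_t\psi\|^2=\int\|a_\uparrow(h_{t,z})a_\downarrow(h_{t,z})\psi\|^2dz$. Let $B_0:H^2\to L^2$ be $\sqrt{NM}$ times the trace on $\{x_1=y_1\}$.

With the unitary Fourier transform, for $t\ge0$,
$$\widehat{B_t^*\xi}=\frac{(2\pi)^{-3/2}}{\sqrt{NM}}\sum_{i,j}e^{-t(p_i^2+k_j^2)}\hat\xi_{ij},\qquad \hat\xi_{ij}=(-1)^{i+j}\hat\xi\big(p_i+k_j,(p_l)_{l\ne i},(k_l)_{l\ne j}\big).$$
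Both $B_tG\to B_0G$ and $GB_t^*\to GB_0^*$ hold strongly as $t\to0$.

Write $P=p_1+k_1$ and $\omega=P^2/2+\sum_{i\ge2}p_i^2+\sum_{j\ge2}k_j^2+\lambda$, and set
$$T(\xi)=\frac1{8\pi}\int\sqrt{\omega/2}\;|\hat\xi|^2-(2\pi)^{-3}\sum_{(i,j)\ne(1,1)}\int\frac{\overline{\hat\xi_{11}}\,\hat\xi_{ij}}{E_0+\lambda}.$$
Up to normalization, the form of [5, 6, 8, 9] is
$$F(\psi)=\|\varphi\|_\lambda^2-\lambda\|\psi\|^2+T(\xi)-\frac\kappa{8\pi}\|\xi\|^2, \tag{6}$$
defined on $\psi=\varphi+GB_0^*\xi$ with $\varphi\in H^1$ and $\xi\in H^{1/2}$. It is standard that this decomposition is unique and that $F$ does not depend on $\lambda$. We call $\xi$ the *charge* of $\psi$. If $NM=0$, then $F$ is the free form and $B_t=0$.

For $N=M=1$, formula (6) reads
$$q_\kappa^{(2)}(\psi)+\lambda\|\psi\|^2=\|\varphi\|_\lambda^2+\frac1{8\pi}\int\Big(\sqrt{P^2/4+\lambda/2}-\kappa\Big)|\hat\xi(P)|^2dP. \tag{7}$$
For $\lambda>2\kappa_+^2$, the right side is equivalent to the squared norm of $H^1\times H^{1/2}$. Hence $q^{(2)}_\kappa$ is closed and bounded below by $-2\kappa_+^2$. For $\kappa>0$ this bound is sharp: take $\lambda=2\kappa^2$, $\varphi=0$, and $\hat\xi$ concentrated near $0$.

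For $u>0$ define
$$c_u=(2\pi)^{-3}\int_{\mathbb R^3}\frac{e^{-2up^2}}{2p^2}dp=\frac1{8\pi\sqrt{2\pi u}} .$$

**Lemma 6.** *The form $T$ is bounded on $H^{1/2}$. For $\xi\in H^{1/2}$, and with either $s=t$ or $s=0$,*
$$c_{t+s}\|\xi\|^2-\langle B_t^*\xi,GB_s^*\xi\rangle\to T(\xi)\qquad(t\downarrow0).$$

*Proof.* By antisymmetry,
$$\langle B_t^*\xi,GB_s^*\xi\rangle=(2\pi)^{-3}\sum_{i,j}\int e^{-t(p_1^2+k_1^2)-s(p_i^2+k_j^2)}\,\frac{\overline{\hat\xi_{11}}\,\hat\xi_{ij}}{E_0+\lambda}.$$

*Off-diagonal terms.* We have $\int|p'|^{-2}(p^2+p'^2)^{-1}dp'=2\pi^2/|p|$, so the Schur test gives
$$\iint\frac{|f(p)||g(p')|}{p^2+p'^2}\,dp\,dp'\le2\pi^2\big\||p|^{1/2}f\big\|\,\big\||p|^{1/2}g\big\| .$$
For $(i,j)=(2,1)$, fix $p_1+p_2+k_1$ and all momenta other than these three. For $(i,j)=(2,2)$, fix $p_1+k_1$, $p_2+k_2$ and all momenta other than these four. In both cases $\hat\xi_{11}$ depends only on $p_2$, and $\hat\xi_{ij}$ only on $p_1$. The other cases follow by symmetry.

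Thus the off-diagonal integrals converge absolutely and are bounded by $C\|\xi\|_{H^{1/2}}^2$. Dominated convergence applies to them.

*Diagonal term.* Put $u=t+s$. The term $(1,1)$ combines with $c_u\|\xi\|^2$ to give $\int m_u|\hat\xi|^2$, where
$$\begin{aligned}m_u&=c_u-\frac{e^{-uP^2/2}}{(2\pi)^3}\int\frac{e^{-2up^2}}{2p^2+\omega}\,dp\\&=c_u\big(1-e^{-uP^2/2}\big)+\frac{e^{-uP^2/2}}{(2\pi)^3}\int\frac{\omega\,e^{-2up^2}}{2p^2(2p^2+\omega)}\,dp .\end{aligned}\tag{8}$$
The second line shows that $0\le m_u\le C\sqrt\omega$ and that $m_u\to\sqrt{\omega/2}/(8\pi)$ pointwise. Dominated convergence applies again. ∎

**Lemma 7.** *Every $\psi\in\mathcal D_n\cap\mathcal H_{N,M}$ lies in $D(F)$, and $F(\psi)=\langle\psi,-\Delta\psi\rangle$. The pairs $(\varphi,\xi)$ of such functions are dense in the admissible pairs, in the norm of $H^1\times H^{1/2}$.*

*Proof.* Let $\eta$ be the coefficient in (1) at $x_1=y_1$, and put $\xi=8\pi\sqrt{NM}\,\eta$. Let $w=(-\Delta+\lambda)\psi\in L^2$, computed pointwise. In the relative coordinate, $-2\Delta_r|r|^{-1}=8\pi\delta$. Hence $(H_0+\lambda)\psi=w+B_0^*\xi$ as distributions.

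It follows that $\psi=\varphi+GB_0^*\xi$ with $\varphi=Gw\in H^2$, and
$$\langle\psi,w\rangle=\|\varphi\|_\lambda^2+\langle\xi,B_0\varphi\rangle .$$
To compute the last term, use
$$h_{t,z}(x)h_{t,z}(y)=h_{2t}(x-y)\,h_{t/2}\big(z-\tfrac{x+y}2\big),\qquad\int h_{2t}(r)\frac{e^{-\kappa|r|}}{|r|}dr=8\pi c_t-\kappa+O(\sqrt t).$$
Since $h_{t/2}*\eta=\eta+O(t)$, condition (1) gives $B_t\psi=(c_t-\kappa/8\pi)\xi+O(\sqrt t)$ in $L^2$. By Lemma 6,
$$\langle\xi,B_0\varphi\rangle=\lim_{t\to0}\big(\langle\xi,B_t\psi\rangle-\langle B_t^*\xi,GB_0^*\xi\rangle\big)=T(\xi)-\frac\kappa{8\pi}\|\xi\|^2 .$$
This proves the identity.

For density, recall that smooth compactly supported functions vanishing near finitely many subspaces of codimension three are dense in $H^1$, and hence in $H^{1/2}$. Given $(\varphi,\xi)$, approximate $\xi$ by such a function $\xi'$, with the same symmetry and vanishing near all coincidences of its arguments.

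Multiply the right side of (1), with $\eta=\xi'/(8\pi\sqrt{NM})$, by a narrow cutoff in $|x_1-y_1|$. Summing its signed copies over the $NM$ pairs gives $\psi'=\varphi'+GB_0^*\xi'\in\mathcal D_n$. Now add to $\psi'$ an antisymmetric function in $C_c^\infty(\mathbb R^{3n}\setminus\Sigma)$ that approximates $\varphi-\varphi'$ in $H^1$. This does not change the charge. ∎

### 3.2 Regularization

For small $t>0$ define
$$H^t_\kappa=H_0-g_t(\kappa)B_t^*B_t,\qquad g_t(\kappa)^{-1}=c_{2t}-\frac\kappa{8\pi}>0 .$$

**Lemma 8.**

*(a) For each $\psi\in D(F)$ there are $\psi_t\in H^1$ with $\psi_t\to\psi$ in $L^2$ and $\limsup_{t\to0}\langle\psi_t,H^t_\kappa\psi_t\rangle\le F(\psi)$.*

*(b) Let $N=M=1$. If $\alpha_t\in H^1$ and $\alpha_t\to\alpha$ in $L^2$, then $\liminf_{t\to0}\langle\alpha_t,H^t_\kappa\alpha_t\rangle\ge q^{(2)}_\kappa(\alpha)$.*

*Proof.* Write $g=g_t(\kappa)$. For $\psi_t=\varphi+GB_t^*\xi$, expanding the squares gives
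$$\langle\psi_t,(H^t_\kappa+\lambda)\psi_t\rangle=\|\varphi\|_\lambda^2+\langle\xi,(g^{-1}-B_tGB_t^*)\xi\rangle-g\,\|B_t\psi_t-g^{-1}\xi\|^2. \tag{9}$$

For (a), take $\varphi$ and $\xi$ from (6), drop the last term of (9), and apply Lemma 6.

For (b), fix $\lambda>2\kappa_+^2$. Put $\xi_t=gB_t\alpha_t$ and $\varphi_t=\alpha_t-GB_t^*\xi_t$. The last term of (9) now vanishes, so
$$\langle\alpha_t,(H^t_\kappa+\lambda)\alpha_t\rangle=\|\varphi_t\|_\lambda^2+\int\Big(m_{2t}(P)-\frac\kappa{8\pi}\Big)|\hat\xi_t|^2dP .$$
By the first line of (8), $m_{2t}(P)\ge m_{2t}(0)$. The multiplier is therefore bounded below by a positive constant for small $t$.

Along a sequence on which the energies are bounded, we may thus assume $\varphi_t\rightharpoonup\varphi$ in $H^1$ and $\xi_t\rightharpoonup\xi$ in $L^2$. Then $\alpha=\varphi+GB_0^*\xi$. On each ball in $P$, the multiplier converges boundedly to the one in (7). Weak lower semicontinuity on these balls, followed by monotone convergence, proves (b). ∎

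### 3.3 Proof of Theorem 1

We take direct sums over the spin sectors. Let $\Psi\in\mathcal H_n\cap H^1$ and $\alpha_\sigma=\sqrt{\gamma_\sigma}$. The kernel of $\alpha_\sigma$ is Hermitian, so
$$\|\nabla\Psi\|^2=\sum_\sigma{\rm tr}(-\Delta\gamma_\sigma)=\frac12\sum_\sigma\|\nabla\alpha_\sigma\|^2_{L^2(\mathbb R^6)} .$$

The heat kernel is real, so $\langle h_{t,z},\alpha_\sigma h_{t,z}\rangle=(B_t\alpha_\sigma)(z)$. Since $1/g_t$ is affine in $\kappa$, we also have $g_t(\kappa)^2\le g_t(\kappa_\uparrow)g_t(\kappa_\downarrow)$. Lemma 5 now yields
$$g_t(\kappa)\|B_t\Psi\|^2\le g_t(\kappa)\int(B_t\alpha_\uparrow)(B_t\alpha_\downarrow)\,dz\le\frac12\sum_\sigma g_t(\kappa_\sigma)\|B_t\alpha_\sigma\|^2 .$$
Therefore
$$\langle\Psi,H^t_\kappa\Psi\rangle\ge\frac12\sum_\sigma\langle\alpha_\sigma,H^t_{\kappa_\sigma}\alpha_\sigma\rangle. \tag{10}$$

The map $\Psi\mapsto\gamma_\sigma$ is continuous into the trace class. The Powers–Størmer inequality [15] states that $\|\sqrt A-\sqrt B\|_{\rm HS}^2\le\|A-B\|_1$. Hence $\Psi\mapsto\sqrt{\gamma_\sigma}$ is continuous into $L^2(\mathbb R^6)$.

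For $\Psi\in D(F)$, apply (10) to the functions of Lemma 8(a), and then use Lemma 8(b). This proves (2) with $F$ in place of $q_\kappa$.

In particular $F$ is bounded below. By Lemma 7, $-\Delta$ on $\mathcal D_n$ is symmetric and bounded below, and the form $q_\kappa$ of its Friedrichs extension is the closure of $F$. Inequality (2) extends to $D(q_\kappa)$ because $q^{(2)}_{\kappa_\sigma}$ is lower semicontinuous.

For normalized $\Psi\in\mathcal H_{N,M}$, (2) gives
$$q_\kappa(\Psi)\ge-N(\kappa_\uparrow)_+^2-M(\kappa_\downarrow)_+^2 .$$
The choice $\kappa_\uparrow=2\kappa M/n$, $\kappa_\downarrow=2\kappa N/n$ proves (3).

For $\kappa\le0$, sharpness follows by dilating a function in $C_c^\infty(\mathbb R^{3n}\setminus\Sigma)$. For $\kappa>0$ and $N=M$, place $N$ compactly supported two-body states of energy close to $-2\kappa^2$ in disjoint regions. Their energies add, by rule (B) of Section 5. ∎

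## 4. Proof of Theorem 2

Let $\alpha=\sqrt{\gamma_\sigma}$ and $\rho(x)=\int|\alpha(x,y)|^2dy$. The Pauli principle gives $0\le\alpha\le1$ as an operator. Formula (7) is affine and nonincreasing in $\kappa$, so
$$q^{(2)}_\kappa=\tfrac12q^{(2)}_0+\tfrac12q^{(2)}_{2\kappa}\ge\tfrac12q_0^{(2)}-4\kappa_+^2\|\cdot\|^2,\qquad q_\kappa^{(2)}\ge q^{(2)}_0\ \text{ if }\kappa\le0 . \tag{11}$$
By (2), it suffices to bound $q_0^{(2)}(\alpha)$ from below.

Put $u(x,y)=|x-y|\,\alpha(x,y)$. Then
$$q_0^{(2)}(\alpha)=\int\mathsf t(x)\,dx,\qquad\mathsf t(x)=\int\frac{|\nabla_xu|^2+|\nabla_yu|^2}{|x-y|^2}\,dy. \tag{12}$$
On the core of Lemma 7 this follows by integration by parts, because $|x-y|^{-1}$ is harmonic off the diagonal and $u$ is independent of $x-y$ near it. It extends to the form domain by closure.

### 4.1 The Lieb–Thirring inequality

We combine local exclusion and local uncertainty as in [10, 16], using the covering argument of [17].

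Since $\sqrt{\rho(x)}=\|\alpha(x,x+\cdot)\|$, we have
$$|\nabla\sqrt\rho|^2\le\int|(\nabla_x+\nabla_y)\alpha|^2dy\le2\,\mathsf t. \tag{13}$$

Let $B$ be a unit ball, $y\in\mathbb R^3$ and $w=|\cdot-y|^{-1}$. For $v\in H^1(B)$ with mean $v_B$, we have, uniformly in $y$,
$$\|w(v-v_B)\|_{L^2(B)}\le C\|w\nabla v\|_{L^2(B)},\qquad\|w\|_{L^2(B)}\le C\|w\|_{L^1(B)} .$$
Indeed, if ${\rm dist}(y,B)\ge1$, then $w$ is comparable to a constant on $B$ and Poincaré's inequality applies. Otherwise $w\ge1/3$ on $B$, and we first apply Hardy's inequality to an extension of $v-v_B$. The two bounds imply
$$\|wv\|_{L^2(B)}\le C\|w\nabla v\|_{L^2(B)}+C\Big|\int_Bwv\Big| .$$

Rescale to a ball $B$ of radius $r$, take $v=u(\cdot,y)$, square, and integrate over $y$. Since $\alpha\le1$,
$$\int_B\rho\le C_1\Big(r^2\int_B\mathsf t+\frac{\|\alpha1_B\|^2}{|B|}\Big)\le C_1\Big(r^2\int_B\mathsf t+1\Big). \tag{14}$$

If $\int\rho\le2C_1$, the Sobolev and Hölder inequalities and (13) give $\int\rho^{5/3}\le C\int\mathsf t$.

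Otherwise, every point is the centre of a ball with $\int_B\rho=2C_1$. On such a ball, (14) gives $r^{-2}\le\int_B\mathsf t$. The Sobolev inequality on $B$ then yields
$$\int_B\rho^{5/3}\le C\Big(\int_B\rho\Big)^{2/3}\int_B\big(|\nabla\sqrt\rho|^2+r^{-2}\rho\big)\le C\int_B\mathsf t .$$
By Besicovitch's theorem, any bounded set is covered by such balls with universally bounded overlap.

Hence $\int\rho^{5/3}\le Cq_0^{(2)}(\alpha)$ in both cases. Together with (2) and (11), this proves (4).

### 4.2 The constant 1/5

**Lemma 9.** *Let $0\le v\le1$ with $\int_{\mathbb R^3}v^2=\frac{4\pi}3k_F^3$, and let $D\ge0$. Then*
$$\int k^2\Big(v(k)-\frac D{k^2}\Big)^2dk\ge\frac15\int_{|k|<k_F}k^2\,dk .$$

*Proof.* By scaling, assume $k_F^2=5$. Put $b=\sqrt{1+D}$; by continuity of the bounds below we may assume $b>1$. Over $v\in[0,1]$, the expression $k^2(v-D/k^2)^2-v^2$ is minimized by $v=1$ if $|k|\le b$, and by $v=D/(k^2-1)$ otherwise. The integral of the minimum is $4\pi W$, where
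$$W=\tfrac8{15}b^5-\tfrac53b^3+b-(b^2-1)^2\,{\rm artanh}(1/b).$$
The power series of artanh gives ${\rm artanh}(1/b)\le\frac1b+\frac1{3b(b^2-1)}$. With $x=b^2$, it follows that
$$W\ge\tfrac2{15}f(x),\qquad f(x)=\frac{4x^3-20x^2+20x-5}{\sqrt x}.$$

The derivative $f'$ has the sign of $c(x)=4x^3-12x^2+4x+1$. We have $c(-1)<0<c(0)$ and $c(1)<0<c(2.575)$. So on $[1,\infty)$, $f$ is minimal at the unique root $x_0\in(1,2.575)$ of $c$. Subtracting $c(x_0)=0$ from the numerator gives
$$f(x_0)=\frac{2-8(x_0-1)^2}{\sqrt{x_0}}\ge-\frac{17.845}{\sqrt{2.575}}>-\frac{17.845}{1.6}>-11.16>-5^{3/2}.$$
The first inequality holds because $(2-8(x-1)^2)/\sqrt x$ decreases for $x\ge1$.

The integral in the lemma is therefore at least $4\pi\,5^{3/2}(\frac13-\frac2{15})=\frac{4\pi}5\,5^{3/2}$, which is the claimed value. ∎

For $\alpha\in D(q^{(2)}_0)$ put $A(x,k)=\int\alpha(x,x+s)e^{ik\cdot s}ds$. We claim that, for some $D'\ge0$,
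$$\iint\frac{|\nabla_yu|^2}{|x-y|^2}\ge(2\pi)^{-3}\int k^2\Big(\|A(\cdot,k)\|-\frac{D'}{k^2}\Big)^2dk. \tag{15}$$

First let $\alpha$ be in the core. Put $\eta(x)=u(x,x)$ and $\phi_x(s)=\alpha(x,x+s)-\eta(x)/|s|$. This function is bounded near $0$ and is $O(|s|^{-1})$ at infinity. Integration by parts and Plancherel's theorem give
$$\int\frac{|\nabla_yu|^2}{|x-y|^2}dy=\int|\nabla\phi_x|^2ds=(2\pi)^{-3}\int k^2\Big|A(x,k)-\frac{4\pi\eta(x)}{k^2}\Big|^2dk .$$
The triangle inequality in $L^2(dx)$ gives (15) with $D'=4\pi\|\eta\|$.

For general $\alpha$, approximate from the core. The functions $\|A(\cdot,k)\|$ converge in $L^2(dk)$. The constants $D'$ stay bounded, as one sees by restricting (15) to $1<|k|<2$. Fatou's lemma along a subsequence proves the claim.

Now let $\alpha=\sqrt{\gamma_\sigma}$, which is supported in $\Omega\times\Omega$. The left side of (15) equals $\frac12q_0^{(2)}(\alpha)$. The function
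$$v(k)=|\Omega|^{-1/2}\|A(\cdot,k)\|=|\Omega|^{-1/2}\|\alpha(1_\Omega e^{ik\cdot})\|$$
satisfies $0\le v\le1$ and $(2\pi)^{-3}|\Omega|\int v^2=N_\sigma$, where $N_\sigma={\rm tr}\,\gamma_\sigma$. Lemma 9 gives
$$\tfrac12q_0^{(2)}(\alpha)\ge\tfrac15\cdot\tfrac35(6\pi^2)^{2/3}N_\sigma^{5/3}|\Omega|^{-2/3}.$$
Summing over $\sigma$ and using $N_\uparrow^{5/3}+N_\downarrow^{5/3}\ge2^{-2/3}n^{5/3}$ proves (5). ∎

## 5. Local calculus and the thermodynamic limit

From now on, constants may depend on $\kappa$ but not on $n$. Wave functions are not assumed antisymmetric unless we say so.

For $\delta>0$, choose a smooth positive radial function $f_\delta$ on $\mathbb R^3\setminus\{0\}$ that equals $e^{-\kappa r}/r$ near $0$ and equals $1$ for $r\ge\delta$. Put
$$J=\prod_{i<j}f_\delta(z_i-z_j),\qquad W_\delta=-2\sum_{i<j}\frac{\Delta f_\delta}{f_\delta}(z_i-z_j).$$
The function $W_\delta$ is bounded. Let $U_\delta$ be the open set of configurations in which the pairs $\{i,j\}$ with $r_{ij}\le\delta$ are pairwise disjoint. On $U_\delta$, the weight $J^2$ is locally integrable, and $-\Delta J=W_\delta J$ off $\Sigma$.

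Let $\mathcal L_n$ consist of the functions $\Psi=Ju$, where $u$ is Lipschitz with compact support in $U_\delta$, for some $\delta>0$. The value of $\delta$ can always be decreased, and $\mathcal D_n\subset\mathcal L_n$. Define
$$Q(\Psi)=\int J^2\big(|\nabla u|^2+W_\delta|u|^2\big).$$

**Lemma 10.** *$Q$ does not depend on $\delta$. Every antisymmetric $\Psi\in\mathcal L_n$ is a form-norm limit of elements of $\mathcal D_n$ supported arbitrarily close to ${\rm supp}\,\Psi$, and $q_\kappa(\Psi)=Q(\Psi)$.*

*Proof.* Suppose first that $\Psi$ satisfies the conditions defining $\mathcal D_n$, except possibly antisymmetry. Then $u$ is smooth and $u=u\circ\pi_{ij}$ near $\Sigma_{ij}$. Integration by parts produces no boundary term, and gives $Q(\Psi)=\langle\Psi,-\Delta\Psi\rangle$.

It therefore suffices to approximate any $u$ by such functions in $H^1(J^2dZ)$. We use three steps. Each preserves antisymmetry and enlarges the support arbitrarily little.

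1. Mollify $u$.
2. For all disjoint pairs $\{i,j\}$ and $\{l,m\}$, multiply by a logarithmic cutoff in $s=(r_{ij}^2+r_{lm}^2)^{1/2}$ that vanishes for $s\le\varepsilon^2$ and equals $1$ for $s\ge\varepsilon$. In these two radial variables the measure is comparable to $dr_{ij}\,dr_{lm}$. The squared gradient of the cutoff thus has integral $O(1/|\log\varepsilon|)$. Now $u$ vanishes near all nonsimple points of $\Sigma$.
3. Replace $u$ by $u+\sum_{i<j}\theta(r_{ij}/\varepsilon')(u\circ\pi_{ij}-u)$, where $\theta$ is a cutoff equal to $1$ near $0$. For small $\varepsilon'$, the corrections have disjoint supports and bounded gradients. Their supports have $J^2dZ$-measure $O(\varepsilon')$. ∎

Two rules follow directly from the formula for $Q$.

**(A) Localization.** A *partition* is a finite family of real Lipschitz functions with $\sum_a\chi_a^2=1$ near ${\rm supp}\,\Psi$. Its *cost* is $\sum_a|\nabla\chi_a|^2$. Writing $\langle X\rangle_\Psi=\int X|\Psi|^2$, we have
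$$\sum_aQ(\chi_a\Psi)=Q(\Psi)+\Big\langle\sum_a|\nabla\chi_a|^2\Big\rangle_\Psi .$$
The cost of a product of partitions is the sum of their costs, because $\sum_a\chi_a\nabla\chi_a=0$. Merging several members into $(\sum\chi_a^2)^{1/2}$ does not increase the cost, by Cauchy–Schwarz.

**(B) Separated groups.** Divide the particles into groups. Suppose $\Psi$ vanishes whenever two particles of different groups are closer than some $\delta_0>0$. For $\delta<\delta_0$, the function $J$ factorizes on the support of $\Psi$. So $Q(\Psi)$ is the sum over the groups of the form $Q$ in the variables of that group, integrated over the other variables.

In particular, energies add for antisymmetrized products of states in disjoint regions. For disjoint open sets we obtain
$$E(n_1+n_2,\Omega_1\cup\Omega_2)\le E(n_1,\Omega_1)+E(n_2,\Omega_2). \tag{16}$$

**Proof of Theorem 3.** We use the usual packing argument. The energy $E(n,\Omega)$ is at most the free Dirichlet energy, because $C_c^\infty(\Omega^n\setminus\Sigma)$ is dense in $H^1_0(\Omega^n)$. With (3), this settles the case $\rho=0$.

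For $\rho>0$, let $\bar e(\rho)$ be the upper limit of $L^{-3}E(n,(0,L)^3)$. Take finitely many cubes $\Lambda_j$, integers $n_j$, and weights $\theta_j\ge0$ of sum $1$. Suppose that $|\sum\theta_jn_j/|\Lambda_j|-\rho|\le\varepsilon\rho$, with $0<\varepsilon<1$.

Fill a slab of $(0,L)^3$ of volume fraction $(1-\varepsilon)\theta_j$ with copies of $\Lambda_j$, each containing $n_j$ particles. At most $(2\varepsilon\rho+o(1))L^3$ particles remain. Put them in a free state in the remaining slab, which has volume $\varepsilon L^3$. By (16),
$$\bar e(\rho)\le(1-\varepsilon)\sum_j\theta_j\frac{E(n_j,\Lambda_j)}{|\Lambda_j|}+C\varepsilon\rho^{5/3}.$$

Using one cube, taken along a sequence that realizes the lower limit, shows that the limit exists. Using two cubes proves convexity. Using one fixed cube $\Lambda$ gives
$$E(n,\Lambda)\ge|\Lambda|\,e_\kappa(n/|\Lambda|). \tag{17}$$
By (3), (4) and the free upper bound,
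$$\max\{-\kappa_+^2\rho,\ K\rho^{5/3}-2\kappa_+^2\rho\}\le e_\kappa(\rho)\le c_{\rm TF}\rho^{5/3}. \tag{18}$$
This gives continuity at $0$. For $\kappa=0$, scaling shows that $e_0$ is a multiple of $\rho^{5/3}$, and (5) gives $\xi_{\rm B}\ge1/5$. ∎

## 6. Cutting a state into boxes

Localizing the particles independently does not work here, because it separates singular pairs. We instead keep nearby particles together, on a length scale that depends on the configuration.

Let $n$ be large and $k=\lceil n^{1/20}\rceil$. Let $R_i(Z)$ be the minimum of $1$ and the $k$-th smallest of the numbers $|z_i-z_j|$, $1\le j\le n$. These radii have the following properties:

* The open ball $B(z_i,R_i)$ contains fewer than $k$ particles.
* If $R_i<1$, the closed ball contains at least $k$ particles.
* $|R_i-R_j|\le r_{ij}$, and $|\nabla R_i|\le\sqrt2$.

Throughout this section, $\Psi\in\mathcal D_n$ is normalized and $Q(\Psi)\le C_*n$. Constants may depend on $C_*$.

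**Lemma 11.** $\big\langle\sum_i\max(R_i,n^{-2})^{-2}\big\rangle_\Psi\le Cn$.

*Proof.* Consider the dyadic cubes $I\subset\mathbb R^3$ of side $s_I\in[n^{-2},1]$. Choose $0\le\phi_I\le1$ equal to $1$ on $3I$, supported in $5I$, with $|\nabla\phi_I|\le C/s_I$. Put $\nu_I=\sum_i\phi_I(z_i)^2$, so that $|\nabla\nu_I|^2\le Cs_I^{-2}\nu_I$. We keep only the finitely many $I$ for which $\nu_I$ does not vanish on ${\rm supp}\,\Psi$.

For a family $S$ of these cubes, let $V_S=\sum_{I\in S}s_I^{-2}\phi_I^2$. At each point, this sum is at most a constant times the largest $s_I^{-2}$ that contributes. Hence $\int V_S^{5/2}\le C\sum_{I\in S}s_I^{-2}$. By (4) and Young's inequality, every antisymmetric $\Phi\in\mathcal L_n$ satisfies
$$Q(\Phi)+2n\kappa_+^2\|\Phi\|^2\ge\Big\langle\sum_{I\in S}s_I^{-2}(\nu_I-C)\Big\rangle_\Phi. \tag{19}$$

Let $\vartheta(t)=\frac\pi2\min(1,t/k)^{40}$, and define the partition
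$$\chi_S=\prod_{I\in S}\sin\vartheta(\nu_I)\prod_{I\notin S}\cos\vartheta(\nu_I).$$
Each $\chi_S$ is symmetric in the particles, and $\sum_{S\ni I}\chi_S^2=\sin^2\vartheta(\nu_I)$. Since $\vartheta'(t)\le40\vartheta(t)/t$, the cost is at most $C\sum_Is_I^{-2}\nu_I^{-1}\sin^2\vartheta(\nu_I)$.

Apply (19) to each $\chi_S\Psi$ and use (A). This gives
$$Cn\ge\Big\langle\sum_Is_I^{-2}\,\Gamma(\nu_I)\Big\rangle_\Psi,\qquad\Gamma(t)=(t-C-C/t)\sin^2\vartheta(t).$$
There is a constant $t_0$ such that $\Gamma(t)\ge\frac t2\sin^2\vartheta(t)$ for $t\ge t_0$. For $t\le t_0$ we have $\Gamma(t)\ge-Ck^{-80}t\ge-Cn^{-4}t$. Since $\sum_Is_I^{-2}\nu_I\le Cn^5$, we conclude that
$$\Big\langle\sum_{I:\ \nu_I\ge k}s_I^{-2}\nu_I\Big\rangle_\Psi\le Cn .$$

Put $\tilde R_i=\max(R_i,n^{-2})$. If $R_i<1$, choose $I\ni z_i$ with $\tilde R_i\le s_I<2\tilde R_i$. Then $\nu_I\ge k$ and $\phi_I(z_i)=1$. Hence $\sum_i\tilde R_i^{-2}\le n+4\sum_{\nu_I\ge k}s_I^{-2}\nu_I$, which proves the lemma. ∎

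**Proposition 12.** *Let $\ell=n^{1/6}$. There is a tiling $(\Lambda_\tau)_{\tau\in\mathbb Z^3}$ by cubes of side $\ell$, and there are finitely many $\Psi_A\in\mathcal L_n$, indexed by maps $A:\{1,\dots,n\}\to\mathbb Z^3$, with the following properties. Here $\Lambda'_\tau$ is the open cube of side $\ell+6$ concentric with $\Lambda_\tau$.*

1. *$\sum_A|\Psi_A|^2\le|\Psi|^2$ and $\sum_A\|\Psi_A\|^2\ge1-C/n$.*
2. *$\sum_AQ(\Psi_A)\le Q(\Psi)+Cn/(\log n)^2$.*
3. *On ${\rm supp}\,\Psi_A$ we have $z_i\in\Lambda'_{A(i)}$ for all $i$, and*
$$Q(\Psi_A)\ge\sum_\tau E\big(|A^{-1}(\tau)|,\Lambda'_\tau\big)\,\|\Psi_A\|^2 .$$

*Proof.* Write ${\rm cl}(s)=\min(1,\max(0,s))$.

*Step 1: removing very dense configurations.* Let $R_*=\min_iR_i$, and put
$$\beta=\frac\pi2\,{\rm cl}\Big(2+\frac{\log R_*}{\log n}\Big),\qquad\Psi'=(\sin\beta)\Psi .$$
Lemma 11 gives $\langle|\nabla\beta|^2\rangle_\Psi\le Cn/(\log n)^2$. Since $\cos\beta=0$ for $R_*\ge1/n$, it also gives $\|(\cos\beta)\Psi\|^2\le C/n$. By (A) and (3),
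$$Q(\Psi')\le Q(\Psi)+Cn/(\log n)^2 .$$
On ${\rm supp}\,\Psi'$ we have $R_*\ge n^{-2}$, and therefore $\langle\sum_iR_i^{-2}\rangle_{\Psi'}\le Cn$.

*Step 2: choosing the tiling.* Let $d(z)$ be the distance from $z$ to the faces of the tiling. Averaging over translations, we can choose the tiling so that
$$\Big\langle\sum_iR_i^{-2}\,1_{\{d(z_i)\le6\}}\Big\rangle_{\Psi'}\le Cn/\ell. \tag{20}$$
Normalize the functions $(1-{\rm dist}(z,\Lambda_\tau))_+$ to obtain functions $w_\tau$ with $\sum_\tau w_\tau^2=1$. Then $\sum_\tau|\nabla w_\tau|^2\le C1_{\{d\le1\}}$.

*Step 3: a random assignment.* With $R_{ij}=\min(R_i,R_j)$, set
$$\vartheta_{ij}=\frac\pi2\,{\rm cl}\big(6-d(z_i)\big)\,{\rm cl}\big(6-d(z_j)\big)\,{\rm cl}\Big(2-\frac{4k\,r_{ij}}{R_{ij}}\Big).$$
Given $Z$, make the following independent random choices:

* Join each pair $i<j$ by a bond with probability $\sin^2\vartheta_{ij}$.
* Give particle $i$ the label $\tau$ with probability $w_\tau(z_i)^2$.
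* Order the particles uniformly at random.

Let $A(i)$ be the label of the first particle in the connected component of $i$. Define
$$\chi_A(Z)={\rm Prob}(A\mid Z)^{1/2},\qquad\Psi_A=\chi_A\Psi' .$$
Property 1 is immediate.

*Step 4: the cost.* The map from bonds, labels and ordering to $A$ does not depend on $Z$. So $(\chi_A)$ arises by merging members of a product partition. By (A), its cost is at most
$$\sum_{i<j}|\nabla\vartheta_{ij}|^2+\sum_{i,\tau}|\nabla w_\tau(z_i)|^2 .$$
We have $|\nabla\vartheta_{ij}|\le Ck/R_{ij}$. This gradient vanishes almost everywhere unless $r_{ij}<R_{ij}/(2k)$ and $d(z_i),d(z_j)\le6$. For each $i$ there are fewer than $k$ such $j$. The cost is thus at most $Ck^3\sum_iR_i^{-2}1_{\{d(z_i)\le6\}}$.

By (20), its expectation in $\Psi'$ is at most $Ck^3n/\ell=O(n^{59/60})$. This proves property 2.

*Step 5: supports.* We claim that the component of $i$ lies in $B(z_i,R_i)$. A particle $j$ in this ball has $R_j<2R_i$, so all its bonds are shorter than $R_i/k$. A self-avoiding path from $i$ would need more than $k$ steps to leave the ball. The ball contains fewer than $k$ particles, so this is impossible.

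It follows that ${\rm dist}(z_i,\Lambda_{A(i)})\le2$ on ${\rm supp}\,\Psi_A$.

Next suppose $r_{ij}\le n^{-2}/(4k)$. If $d(z_i),d(z_j)\le5$, the bond between $i$ and $j$ is certainly present. Otherwise, say $d(z_i)>5$. Then both components lie in $B(z_i,2)$, where all particles receive the same label. In either case $A(i)=A(j)$.

Thus rule (B) applies to the groups $A^{-1}(\tau)$. The construction is covariant under permutations, so $\Psi_A$ is antisymmetric within each group. Rule (B) and Lemma 10 give property 3. ∎

## 7. Proof of Theorem 4

Adding a constant, we may assume $V\ge0$. After a dilation, the Hamiltonian is $H_{n,\kappa}+\sum_iV(\hbar z_i)$. Write $e=e_\kappa$, and let $E^{\rm TF}$ be the infimum in the theorem.

**The limiting problem.** Let $p(\mu)=\sup_{\rho\ge0}(\mu\rho-e(\rho))$. This function is convex and nondecreasing. By (18), it is finite, vanishes for $\mu\le-\kappa_+^2$, and grows superlinearly. Hence
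$$\mathcal G_V(\mu)=\mu-\int p(\mu-V)$$
has a maximizer $\mu_0$. The one-sided derivatives satisfy
$$\int p'_-(\mu_0-V)\le1\le\int p'_+(\mu_0-V).$$

A convex combination $\rho_0$ of $p'_\pm(\mu_0-V)$ therefore has mass $1$. It is bounded and compactly supported. For all $\rho\ge0$,
$$e(\rho)+V\rho\ge\mu_0\rho-p(\mu_0-V),$$
with equality exactly when $\rho\in\partial p(\mu_0-V)$. So $\rho_0$ is a minimizer and $E^{\rm TF}=\mathcal G_V(\mu_0)$. Every minimizer takes values in $\partial p(\mu_0-V)$ almost everywhere.

**Upper bound.** Cover ${\rm supp}\,\rho_0$ by finitely many cubes $C_j$ of a grid of mesh $s$, and put $m_j=\int_{C_j}\rho_0$. Choose integers $n_j$ with $\sum n_j=n$ and $n_j/n\to m_j$. Place an approximate ground state of $n_j$ particles in each open cube $\hbar^{-1}C_j$. Rule (B), Theorem 3 and Jensen's inequality give
$$\limsup_{n\to\infty}\frac{E_n(V)}n\le\sum_j\Big(s^3e(m_j/s^3)+m_j\sup_{C_j}V\Big)\le\int e(\rho_0)+\sum_jm_j\sup_{C_j}V .$$
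As $s\to0$, the right side tends to $E^{\rm TF}$.

**Lower bound.** Choose a normalized $\Psi\in\mathcal D_n$ with energy at most $E_n(V)+1$. The upper bound gives $Q(\Psi)\le C_*n$, so Proposition 12 applies.

Put $V_\tau=\inf_{z\in\Lambda'_\tau}V(\hbar z)$. For any integers $n_\tau\ge0$ of sum $n$, inequality (17) gives
$$\sum_\tau\big(E(n_\tau,\Lambda'_\tau)+n_\tau V_\tau\big)\ge\mu_0n-(\ell+6)^3\sum_\tau p(\mu_0-V_\tau)=n\big(\mathcal G_V(\mu_0)+o(1)\big).$$
The last step is convergence of Riemann sums of mesh $\hbar\ell=n^{-1/6}$ for the continuous, compactly supported function $p(\mu_0-V)$. It is uniform in the position of the tiling. The three properties in Proposition 12 now give $E_n(V)\ge nE^{\rm TF}-o(n)$.

**Densities.** For $\kappa=0$, the function $p$ is a multiple of $\mu_+^{5/2}$, and $p'(\mu_0-V)$ is the stated profile. For general $\kappa$, $p$ is differentiable outside a countable set. Under either hypothesis of the theorem, $p$ is thus differentiable at $\mu_0-V(x)$ for almost every $x$. The minimizer is then unique, and $\rho_0=p'(\mu_0-V)$.

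Let $U\in C_c(\mathbb R^3)$ be real and $s\in\mathbb R$. In the original coordinates,
$$E_n(V+sU)\le E_n(V)+s\int U\rho_{\Psi_n}+o(n).$$
Applying the energy asymptotics to $V+sU$ gives
$$\liminf_{n\to\infty}\frac sn\int U\rho_{\Psi_n}\ge\mathcal G_{V+sU}(\mu_0)-\mathcal G_V(\mu_0)=s\int U\rho_0+o(s).$$
Letting $s\to0$ from both sides shows that $n^{-1}\int U\rho_{\Psi_n}\to\int U\rho_0$. Both $\rho_{\Psi_n}/n$ and $\rho_0$ are probability densities, so the convergence is weak. ∎
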